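\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}

\title{Dimension groups, and integral cohomology of hulls of aperiodic tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\ff}{{\mathbf f}}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\maketitle

\begin{abstract}
The top \v Cech cohomology of the hull of a repetitive aperiodic colouring of $\Z^d$ is an ordered Abelian group. For every $d\geq2$ we determine which ordered groups arise in this way. They are the countable groups, with arbitrary torsion, that are strictly ordered by a dense representation in the affine functions on a Choquet simplex. The cohomology in lower degrees can at the same time be made equal to that of the $d$-torus, or of its product with a finite complex. This extends the Herman--Putnam--Skau realisation theorem to all dimensions. It also settles the range problem for the orbit equivalence invariant of Giordano, Matui, Putnam and Skau: every minimal homeomorphism of the Cantor set is orbit equivalent to a free minimal action of $\Z^d$. The main tool is a Mayer--Vietoris complex for unions of full shifts.
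\end{abstract}

\section{Introduction}

There are by now good methods for computing the cohomology of the hull of a given aperiodic tiling. J.~Anderson and I.~Putnam~\cite{ap} treated substitution tilings, and A.~Forrest, J.~Hunton and J.~Kellendonk~\cite{fhk} treated projection tilings. P.~Kalugin~\cite{kalugin} expressed the cohomology of rational projection tilings through an arrangement of affine subtori of a compact torus. F.~G\"ahler, Hunton and Kellendonk~\cite{ghk} studied the torsion which appears over the integers. Motivated by this application, A.~Gorinov and A.~Zakharov~\cite{gz} have given explicit complexes for the integral homology of the complement of an arbitrary arrangement of subtori.

Much less is known about the opposite question: which groups can be the answer? The most important group is the top one. It is ordered, its states are the invariant measures, and their values are the patch frequencies. In dimension one, R.~Herman, Putnam and C.~Skau~\cite{hps} proved that the top groups of minimal Cantor systems are exactly the non-cyclic simple dimension groups.

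In higher dimensions, T.~Giordano, H.~Matui, Putnam and Skau~\cite{gmps2,gmps} proved that the top group modulo its infinitesimals classifies free minimal actions of $\Z^d$ up to orbit equivalence. They left the range of this invariant open. The closest result that we know is due to M.~I.~Cortez and S.~Petite~\cite{cp}, who realised the invariants of all Toeplitz $\Z$-subshifts by Toeplitz $\Z^d$-subshifts. The unit of such a group is divisible by arbitrarily large integers. Products of $\Z$-systems give further examples, but their frequencies are products. Neither construction gives, say, the group $\Z+\theta\Z$ with $\theta$ transcendental. Individual hulls have also been designed to have torsion (Matui~\cite{matui}), no small cocycles (A.~Clark and L.~Sadun~\cite{cs}), or special cup products (J.~Liu, J.~Rosenberg and R.~Trevi\~no~\cite{lrt}).

Here we solve the realisation problem for the top group in every dimension $d\geq2$, including its torsion and its infinitesimals (Theorem~\ref{main}). The examples are subshifts on two symbols, and their lower cohomology is prescribed as well (Theorem~\ref{main1}). The range of the orbit equivalence invariant follows (Corollary~\ref{oe}).

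The construction has two parts. First we take a union of full shifts indexed by the simplices of a finite complex. As for the unions of subtori in~\cite{gz}, a Mayer--Vietoris complex computes the cohomology. It also shows which top classes can be changed by altering a configuration at finitely many sites. Then we make such alterations in large tiles, at a sequence of scales. They do not affect the lower cohomology, and they give exact control of the top group.

Several ingredients are borrowed. The tiles come from markers, as in~\cite{lightwood,gmps}, and the coding which produces a subshift follows W.~Krieger~\cite{krieger}. The interpolation map in Lemma~\ref{soft} is the one by which L.~Poirier and V.~Salo~\cite{ps} define contractible subshifts. The limit is identified by an intertwining argument in the manner of G.~Elliott~\cite{elliott}.

\smallskip

{\bf Organisation of the note.} The results are stated and discussed in Section~\ref{results}. Section~\ref{aux} contains the cohomology calculations, and Section~\ref{proofs} the construction.

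\section{Main results and some comments}\label{results}

\subsection{Notation and main results}

{\bf Systems and hulls.} Throughout, $d\geq2$, $G=\Z^d$ and $T=\R^d/G$. The elements of $G$ are called \emph{sites}, and distances are Euclidean. A \emph{system} is a compact metrisable totally disconnected space $Y$ with an action of $G$. Maps of systems are continuous and equivariant, but need not be surjective. The \emph{hull} of $Y$ is $\Omega_Y=Y\times_G\R^d$. If $Y\subset\{0,1\}^G$ is minimal and the action is free, this is the hull of a repetitive aperiodic tiling by black and white unit cubes.

Let $C(Y)$ be the group of continuous functions $Y\to\Z$. For an Abelian group $A$ we set
$$\HH^k(Y,A)=H^k(G,C(Y)\otimes A)\cong\check H^k(\Omega_Y,A),$$
and we omit $A$ when it is $\Z$. These functors take inverse limits to direct limits, and vanish for $k>d$. The top group $H(Y)=\HH^d(Y)$ is the group of coinvariants of $C(Y)$, and $\HH^d(Y,A)=H(Y)\otimes A$. A function whose class $[f]\in H(Y)$ is zero is a \emph{coboundary}. The classes of non-negative functions form the cone $H(Y)^+$, and $[1]$ is the \emph{unit}.

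\smallskip

{\bf Choquet groups.} Let $S$ be a non-empty metrisable Choquet simplex, and let $\Aff(S)$ be the space of continuous affine functions on $S$. Suppose we are given a countable Abelian group $D$, a homomorphism $a\mapsto\hat a$ from $D$ to $\Aff(S)$ with dense image $\hat D$, and an element $u$ with $\hat u=1$. Put
$$D^+=\{0\}\cup\{a\in D:\hat a>0\text{ everywhere on }S\}.$$
We call $(D,D^+,u)$ a \emph{Choquet group}. The kernel of $a\mapsto\hat a$ is the group of \emph{infinitesimals}. It can be any countable Abelian group.

We use the following results of Effros, Handelman and Shen~\cite{ehs}. The torsion free Choquet groups are exactly the non-cyclic simple dimension groups with an order unit. Every such group, in particular $\hat D$, is a direct limit of groups $\Z^m$ with their standard order, along positive homomorphisms.

\smallskip

{\bf Results.} Isomorphisms of ordered groups are required to preserve the units.

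\begin{theorem}\label{main}
Let $d\geq2$. The following conditions on an ordered group with unit $(D,D^+,u)$ are equivalent.
\begin{enumerate}
\item[(a)] It is a Choquet group.
\item[(b)] It is isomorphic to $H(X)$ for a free minimal action of $\Z^d$ on a Cantor set $X$.
\item[(c)] It is isomorphic to $H(X)$ for a free minimal subshift $X\subset\{0,1\}^{\Z^d}$ such that $\check H^k(\Omega_X)\cong H^k(T)$ for all $k<d$.
\end{enumerate}
\end{theorem}

The implication (a)$\Rightarrow$(c) is the case $F=\mathrm{pt}$ of the next result. For a connected complex $F$, let $\av:H^d(T\times F)\to H^d(T)=\Z$ be the restriction to $T\times\mathrm{pt}$.

\begin{theorem}\label{main1}
Let $F$ be a connected finite simplicial complex of dimension less than $d$. Let $D$ be a Choquet group which contains $E_0=H^d(T\times F)$ as a subgroup. Assume that $u$ is the pull-back of the fundamental class of $T$, and that $\hat e$ is the constant $\av(e)$ for all $e\in E_0$. Then there is a free minimal subshift $X\subset\{0,1\}^{\Z^d}$ such that
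$$\check H^k(\Omega_X)\cong H^k(T\times F)\quad(k<d),\qquad (H(X),H(X)^+,[1])\cong(D,D^+,u).$$
\end{theorem}

\subsection{Comments}

{\bf Orbit equivalence.} Let $D_m(X)$ be the quotient of $H(X)$ by the classes which have integral zero for every invariant measure. The main theorem of~\cite{gmps} says that a free minimal Cantor $\Z^d$-system is orbit equivalent to a minimal homeomorphism. It also says that two such systems, possibly with different $d\geq1$, are orbit equivalent if and only if their groups $D_m$ are isomorphic as ordered groups with unit. The invariant probability measures are the states of $H(X)$, so $H(X)$ determines $D_m(X)$. Applying Theorem~\ref{main} to the dimension group of a minimal homeomorphism~\cite{hps} we get the following.

\begin{cor}\label{oe}
For every $d\geq2$, every minimal homeomorphism of the Cantor set is orbit equivalent to a free minimal $\Z^d$-subshift. The range of $D_m$ on free minimal Cantor $\Z^d$-systems consists of all non-cyclic simple dimension groups with order unit and without non-zero infinitesimals.
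\end{cor}

{\bf Frequencies.} The \emph{frequency module} of a uniquely ergodic system is the group generated by the measures of the clopen sets. The case where $S$ is a point gives the next result.

\begin{cor}
For every $d\geq2$, every countable dense subgroup of $\R$ containing $1$ is the frequency module of a uniquely ergodic, free and minimal $\Z^d$-subshift.
\end{cor}

For $d\leq3$ the frequency module is also the group of gap labels, see~\cite[Corollary 9.5]{adrs}.

\smallskip

{\bf Torsion.} Taking $D=\Q\oplus A$, with $A$ infinitesimal, we see that $\Q\oplus A$ is the top cohomology of a hull for every countable Abelian group $A$. So every countable Abelian torsion group is the torsion of $\check H^2$ of a planar tiling space. Now let $2\leq k<d$, let $F$ be a wedge of spheres and Moore spaces, and take $D=\Q\oplus\ker\av$. Then Theorem~\ref{main1} shows that every finitely generated Abelian group is a direct summand of $\check H^k$ of a $d$-dimensional hull.

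\smallskip

{\bf What is not proved.} The description of the top group is complete, but we do not describe all possible sequences of lower groups. We also make no claim that our subshifts are substitution or projection tilings.

\section{Cohomology of unions of full shifts}\label{aux}

{\bf Sums and increments.} For a function $f$ on a system and a finite set $U\subset G$ we write
$$f[U](y)=\sum_{g\in U}f((-g)y).$$
Let $\partial U$ be the set of sites of $U$ with a nearest neighbour outside $U$. If $f$ is a fixed coboundary, then $f[U]=O(|\partial U|)$.

A \emph{shift} is a closed invariant subset of $\mathcal A^G$, where $\mathcal A$ is a finite $G$-set and $(gy)(h)=g\cdot y(h-g)$. A map of shifts is given by a local rule of finite radius. We write $y\sim y'$ if $y$ and $y'$ differ at finitely many sites. In this case the \emph{increment}
$$\delta_{y,y'}(f)=f[U](y')-f[U](y)$$
does not depend on $U$ once $U$ is large, and it depends only on the class $[f]$.

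\begin{lemma}\label{full}
Let $\sigma$ be a non-empty finite set with trivial action, and let $Y$ be a shift. The map $\HH^k(Y,A)\to\HH^k(\sigma^G\times Y,A)$ is bijective for $k<d$. For $k=d$ it is injective, and its image contains every class whose increments between points $(x,y)\sim(x',y)$ all vanish.
\end{lemma}
\begin{proof}
Fix $v\in\sigma$. For a finite $U\subset G$ and a map $c:U\to\sigma\setminus\{v\}$, let $m_c$ be the indicator of the condition $x|_U=c$. These \emph{monomials} form a basis of $C(\sigma^G)$, and $G$ permutes the non-constant ones freely. So $C(\sigma^G\times Y)$ is the direct sum of $C(Y)$ and of modules $\Z[G]\otimes C(Y)$, one for each orbit of non-constant monomials. Such a module has cohomology in degree $d$ only, where it is $C(Y)$. The same holds after tensoring with $A$.

For $U'\subset U$ let $c_{U'}\in\sigma^G$ be equal to $c$ on $U'$ and to $v$ elsewhere. By M\"obius inversion, the component of $[f]$ at the orbit of $m_c$ is the function
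\begin{equation}\label{mobius}
y\mapsto\sum_{U'\subset U}(-1)^{|U\setminus U'|}\,\delta_{(c_\varnothing,y),(c_{U'},y)}(f).
\end{equation}
It is zero if the increments are.
\end{proof}

{\bf Colourings and tiles.} For an integer $r\geq1$ let $\Col_r$ be the shift of all maps $G\to\{1,\ldots,(2r+1)^d\}$ which take distinct values at distinct sites at distance $\leq r$. There are more colours than sites within distance $r$ of a given one, itself excluded. So any partial colouring can be completed greedily.

A colouring determines a set of \emph{markers}: go through the colours in order, and select a site if no site within distance $r$ has been selected before. Assign each site to its nearest marker, breaking ties by the lexicographic order. The resulting sets are the \emph{tiles}. Up to boundary points, a tile is the set of sites in a convex polytope which contains the ball of radius $r/2$ about the marker and lies in the ball of radius $r+\sqrt d$. So a tile $\tau$ has $|\tau|\asymp r^d$, and $O(r^{d-1})$ of its sites lie within any fixed distance of its complement.

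On a system which maps to $\Col_r$, a function $f$ has the same class as the function which is $f[\tau]$ when $0$ is the marker of a tile $\tau$, and zero when $0$ is not a marker. To see this, split $f$ according to the position of $0$ relative to its marker, and translate the pieces.

We call a shift \emph{soft} if it is a finite product of shifts $\Col_r$ and of full shifts with trivial action on the alphabet.

\begin{lemma}\label{soft}
Lemma~\ref{full} remains true if $\sigma^G$ is replaced by any soft shift $Z$.
\end{lemma}
\begin{proof}
We need a map $h:\{0,1\}^G\times Z\times Z\to Z$ with $h(\mathbf 0,z,z')=z$ and $h(\mathbf 1,z,z')=z'$, and an invariant homomorphism $\nu:C(Z)\to\Z$ with $\nu(1)=1$. Both can be constructed factor by factor, and for a full shift they clearly exist.

For $\Col_r$ we define $h(t,z,z')$ as follows. The sites where $t=0$ get their colour from $z$. The other sites are treated in the order of their colours in $z'$. Each gets its colour from $z'$ unless this creates a conflict, in which case it gets the least available colour. Colouring $G$ by the residues modulo $r+1$ or $r+2$ gives two orbits of coprime sizes $(r+1)^d$ and $(r+2)^d$. An integer combination of the sums over these orbits gives $\nu$.

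The homomorphism $\nu$ splits $C(Y)\to C(Z\times Y)$, which proves injectivity. Let $\alpha\in\HH^k(Z\times Y,A)$, and if $k=d$ assume that its increments in the direction of $Z$ vanish. By Lemma~\ref{full}, the class $(h\times\mathrm{id})^*\alpha$ comes from $Z\times Z\times Y$. Restricting to $\mathbf 0$ and $\mathbf 1$ we find that the two pull-backs of $\alpha$ to $Z\times Z\times Y$ agree. Applying $\nu$ to the second factor shows that $\alpha$ comes from $Y$.
\end{proof}

{\bf A Mayer--Vietoris complex.} A \emph{$G$-complex} will mean a connected finite simplicial complex $F$ on which $G$ acts through a free simplicial action of a finite quotient group. The trivial action is allowed. Put $F_{hG}=F\times_G\R^d$. We identify a simplex $\sigma$ with its set of vertices, and define
$$W(F)=\bigcup_{\sigma}\sigma^G .$$
Let $W_R(F)$ be the shift of all maps from $G$ to the vertices of $F$ whose values on each ball of radius $R$ span a simplex. Then $W(F)=\bigcap_RW_R(F)$. Moreover, on any ball of radius $R$ a point of $W_R(F)$ agrees with a point of $W(F)$.

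\begin{lemma}\label{mv}
For a $G$-complex $F$ and a soft shift $Z$ there is an $H^*(G)$-linear map
$$\gamma:H^k(F_{hG},A)\to\HH^k(W(F)\times Z,A),$$
natural in $A$, in $Z$, and for equivariant simplicial maps. It is bijective for $k<d$. For $k=d$ it is injective, and its image contains every class all of whose increments vanish.
\end{lemma}
\begin{proof}
By Lemma~\ref{soft} we may omit $Z$. Consider the complex of $G$-modules
$$\mathcal C^p=\bigoplus_{\sigma_0\subseteq\cdots\subseteq\sigma_p}C(\sigma_0^G),$$
with the alternating sum of the face maps as differential. It is the complex of sections of a complex of sheaves on $W(F)$. The stalk at $x$ is the cochain complex of the poset of all simplices that contain the values of $x$, and this poset has a least element. Sheaves on $W(F)$ have no higher cohomology, so $\mathcal C^*$ is a resolution of $C(W(F))$.

The constant functions form a subcomplex $\mathcal C_0^*$, the cochain complex of the face poset of $F$. The hypercohomology of $G$ with coefficients in $\mathcal C^*_0\otimes A$ is $H^*(F_{hG},A)$, and we let $\gamma$ be induced by the inclusion.

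Choose a vertex in every simplex, equivariantly. The resulting non-constant monomials show that every $\bar{\mathcal C}^p=\mathcal C^p/\mathcal C_0^p$ is a free $\Z[G]$-module. So the hypercohomology of $\bar{\mathcal C}^*\otimes A$ vanishes in degrees less than $d$, and in degree $d$ it embeds in the coinvariants of $\bar{\mathcal C}^0\otimes A$. The coordinates of the image of $[f]$ in these coinvariants are alternating sums of increments, as in~(\ref{mobius}). The long exact sequence now gives the lemma.
\end{proof}

{\bf A tower of complexes.} From now on $F$ and $D$ are as in Theorem~\ref{main1}. Let $E\subset D$ consist of the elements which have a positive multiple in $E_0$. Then $D/E$ is torsion free, $\av$ extends to a homomorphism $E\to\Q$, and $\hat e=\av(e)$ for all $e\in E$.

\begin{lemma}\label{tower}
There are $G$-complexes and equivariant simplicial maps $F=F_0\leftarrow F_1\leftarrow\cdots$ such that the maps $H^k((F_n)_{hG})\to H^k((F_{n+1})_{hG})$ have the following properties.
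\begin{enumerate}
\item[(i)] For $k<d$ they are bijective.
\item[(ii)] For $k=d$ they are injective, and the union of the groups $E_n=H^d((F_n)_{hG})$ is isomorphic to $E$ over~$E_0$.
\item[(iii)] For $k=d+1$ they vanish on the torsion subgroups.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K$ be a $G$-complex and let $\alpha\in H^d(K_{hG},\Z/q)$. With finite coefficients, the cohomology of $\Z^d$ is the direct limit of the cohomology of its finite quotients~\cite[I.2.6]{serre}. Comparing the spectral sequences of the Borel constructions, we see that $\alpha$ comes from $K_{h\Gamma}$ for some finite quotient $\Gamma$ of $G$ which acts on $K$.

The homotopy fibre of the resulting map $K_{h\Gamma}\to K(\Z/q,d)$ has a CW model with finite skeleta. Replace its $(d+3)$-skeleton by a finite simplicial complex, and let $K'$ be the $\Gamma$-covering of this complex. Since $d\geq2$, the space $K(\Z/q,d-1)$ is connected, so $K'$ is a $G$-complex. It maps equivariantly to $K$. As $\Gamma$ acts freely on $K'$, we can make this map simplicial by equivariant simplicial approximation.

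In degrees $\leq d+2$, the space $K'_{hG}$ has the cohomology of the homotopy fibre of $\alpha$, which is a principal $K(\Z/q,d-1)$-fibration over $K_{hG}$. The first non-zero reduced integral cohomology group of $K(\Z/q,d-1)$ is $\Z/q$ in degree $d$. So the Serre spectral sequence gives isomorphisms in degrees less than $d$, and an exact sequence
$$0\to H^d(K_{hG})\to H^d(K'_{hG})\to\Z/q\to H^{d+1}(K_{hG})\to H^{d+1}(K'_{hG}).$$
Here a generator of $\Z/q$ goes to the integral Bockstein $\beta\alpha$.

We use this in two ways. A class of order $q$ in $H^{d+1}(K_{hG})$ has the form $\beta\alpha$. Passing to $K'$ kills it and does not change $H^d$.

Next suppose that $H^d(K_{hG})$ is identified with a subgroup $E'\subset E$, and that $a\in E$ has order $q>1$ modulo $E'$. Let $\alpha$ be the reduction of $e=qa\in E'$. The fibration is then pulled back from $q:K(\Z,d)\to K(\Z,d)$ along $e$. So $H^d(K'_{hG})$ contains a class $e'$ with $qe'=e$ which generates the quotient $\Z/q$, and hence $H^d(K'_{hG})\cong E'+\Z a$.

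Enumerate $E$. To get $F_{n+1}$ from $F_n$, kill the torsion of $H^{d+1}((F_n)_{hG})$ in finitely many steps, and then adjoin the next element of $E$.
\end{proof}

We fix such a tower and regard the $E_n$ as subgroups of $D$. Note that $\gamma(u)=[1]$.

\begin{lemma}\label{topclasses}
(i) If a function $\tilde e$ on $W(F_n)$ represents $\gamma(e)$, $e\in E_n$, then $\tilde e[U]=\av(e)|U|+O(|\partial U|)$.

(ii) For large $R$ the map $\gamma$ lifts to a homomorphism $E_n\to H(W_R(F_n))$ which takes $u$ to $[1]$, and whose values have all increments zero.
\end{lemma}
\begin{proof}
(i) Passing to a multiple of $e$ we may assume that $n=0$. By naturality, $\gamma(e)$ restricts to $\av(e)[1]$ on each of the finitely many subshifts $\sigma^G$. So $\tilde e-\av(e)$ is a coboundary on each of them.

(ii) We have $\HH^k(W(F_n))=\varinjlim_R\HH^k(W_R(F_n))$. So finitely many classes, and finitely many relations between them, lift to $W_R(F_n)$ for large $R$. This gives the homomorphism. Let $h_1,\ldots,h_d$ be the standard basis of $H^1(G)$. Since $\dim F<d$, a positive multiple of each generator of $E_n$ has the form $\sum h_i\cup\alpha_i$ with $\alpha_i$ of degree $d-1$. We lift these relations too.

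In the Koszul complex a cocycle $\alpha$ of degree $d-1$ is a vector field $(f^1,\ldots,f^d)$ with zero discrete divergence, and $h_i\cup\alpha=\pm[f^i]$. For $y\sim y'$, the difference of the two vector fields on $G$ has finite support and zero divergence. Multiplying the divergence by the $i$-th coordinate and summing over $G$, we get $\delta_{y,y'}(f^i)=0$.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{main1}}\label{proofs}

\subsection{Blocks and their contents}\label{blocks}

In this subsection we fix $n$, $R$ and a soft shift $Z$, and put
$$Y=W_R(F_n)\times Z,\qquad Y^\infty=W(F_n)\times Z.$$
We also fix a point $o\in Y^\infty$ which is invariant under $NG$ for some $N\geq1$.

\begin{lemma}\label{glue}
There is a $\rho$ with the following property. For all $y,y'\in Y^\infty$ and $U\subset G$, some point of $Y$ agrees with $y$ on $U$ and with $y'$ at all sites at distance more than $\rho$ from $U$.
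\end{lemma}
\begin{proof}
For the factors of $Z$ use greedy colouring. Suppose the first components of $y$ and $y'$ lie in $\sigma^G$ and $\sigma'^G$. Join a vertex of $\sigma$ to a vertex of $\sigma'$ by an edge path, of length bounded in terms of $F_n$. Place the vertices of the path on successive layers of width $2R+1$ around $U$. A ball of radius $R$ meets at most two of the resulting regions, and they are consecutive.
\end{proof}

Choose $w$ so large that membership in $Y$ can be tested on balls of radius $w$. Let $B\subset C(Y)$ be the group of functions that depend only on the sites within distance $w$ of $0$. It is free of finite rank. Put $B^\vee=\Hom(B,\Z)$, and define $\ff:Y\to B^\vee$ by $\ff(y)(f)=f(y)$. The value $\ff(y)$ records the pattern of $y$ on the ball of radius $w$.

Let $M$ be a positive multiple of $N$, and let $Q_M=\{0,\ldots,M-1\}^d$. A \emph{block of size $M$} is a point $b\in Y$ which agrees with $o$ at all sites within distance $2w$ of the complement of $Q_M$. Its \emph{content} is $z_b=\ff[Q_M](b)$. The point $o$ is a block of content $M^d\omega$, where $\omega\in B^\vee\otimes\R$ does not depend on $M$.

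Suppose a point of $Y$ agrees with $o$ on a translate of $Q_M$ by an element of $NG$. Then we can insert a translate of $b$ there. The result lies in $Y$, and the increment of $\ff$ is $z_b-M^d\omega$.

Let $\Lambda\subset B^\vee$ be the subgroup generated by these increments, for all sizes $M$. Let $\Pi$ be the convex hull of all the vectors $z_b/M^d$. It spans the affine space $\omega+\Lambda_\R$, and we write $\Pi^\circ$ for its interior in that space.

\begin{lemma}\label{contents}
(i) Let $y\in Y^\infty$, $y'\in Y$ and $y\sim y'$. Then $\delta_{y,y'}(\ff)\in\Lambda$, and the pattern $\ff(y')$ occurs in some block.

(ii) For $y\in Y^\infty$, the distance from $\ff[Q_M](y)/M^d$ to $\Pi$ tends to $0$ as $M\to\infty$.

(iii) There is a homomorphism $\epsilon:B\to E_{n+1}$ such that on $W(F_{n+1})\times Z$ we have
\begin{equation}\label{split}
\ff=\tilde\epsilon+\mathbf g+\mathbf c.
\end{equation}
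Here $\tilde\epsilon$ is a $B^\vee$-valued function on $W(F_{n+1})$ representing $\gamma\circ\epsilon$, the function $\mathbf g$ takes values in $\Lambda$, and $\mathbf c$ is a coboundary. Moreover $\av\circ\epsilon\in\omega+\Lambda_\R$.
\end{lemma}
\begin{proof}
(i) By Lemma~\ref{glue}, some point $b\sim o$ agrees with $y$ on a given large ball. Replacing $y$ by $y'$ on this ball gives a second point $b'\sim o$. After a translation by an element of $NG$, both are blocks of the same size, and $z_{b'}-z_b=\delta_{y,y'}(\ff)$.

(ii) By Lemma~\ref{glue} there is a block which agrees with $y$ at all but $O(M^{d-1})$ sites of $Q_M$.

(iii) Put $A=B^\vee/\Lambda$. By (i), the class of $\ff$ in $\HH^d(Y^\infty,A)$ has all increments zero. By Lemma~\ref{mv} it comes from $H^d((F_n)_{hG},A)$. By the universal coefficient theorem and Lemma~\ref{tower}(iii), the image of this class in $H^d((F_{n+1})_{hG},A)$ lies in $E_{n+1}\otimes A$. Lift it to $\epsilon\in E_{n+1}\otimes B^\vee$. Then $[\ff]-\gamma\circ\epsilon$ comes from $H(W(F_{n+1})\times Z)\otimes\Lambda$, which gives~(\ref{split}). For the last claim, average~(\ref{split}) over $Q_M$, and use (ii) and Lemma~\ref{topclasses}(i).
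\end{proof}

The next lemma says that contents can be matched exactly.

\begin{lemma}\label{fill}
Let $\zeta\in\Pi^\circ$, and let $M$ be sufficiently divisible. Then there is an $\eta>0$ with the following property for all large $K$. If $z\in KM^d\omega+\Lambda$ and $|z-KM^d\zeta|<\eta K$, then $z$ is the sum of the contents of $K$ blocks of size $M$, among which every block of size $M$ occurs.
\end{lemma}
\begin{proof}
Let $M'$ be a multiple of $M$. A block of size $M$ is also a block of size $M'$, with the same increment. Repeating it periodically gives a block of size $M'$ with the same normalised content. So if $M$ is sufficiently divisible, the increments of the finitely many blocks of size $M$ generate $\Lambda$, and $M^d\zeta$ is interior to the convex hull of their contents.

For small $\eta$ we can then write $z=\sum t_bz_b$ with $\sum t_b=K$ and all $t_b\geq cK$, where $c>0$ is fixed. Round the $t_b$ to integers with sum $K$. The error is a bounded element of $\Lambda$. It is therefore a combination of the $z_b$ with bounded integer coefficients of sum zero. Adding these coefficients keeps all multiplicities positive when $K$ is large.
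\end{proof}

Fix $\epsilon$ as in Lemma~\ref{contents}. We call a homomorphism $\pi:B\to D$ \emph{admissible} if
\begin{itemize}
\item $\pi=\epsilon+\sum_l\lambda_l\,d_l$ for finitely many $\lambda_l\in\Lambda$ and $d_l\in D$, and
\item for every $s\in S$ the functional $\hat\pi(s):f\mapsto\widehat{\pi(f)}(s)$ lies in $\Pi^\circ$.
\end{itemize}

\subsection{The inductive step}

A \emph{stage} consists of $Y$ and $o$ as above, a map $\Phi:Y\to\{0,1\}^G$, a subgroup
$$D_Y=E_n\oplus\Z a_1\oplus\cdots\oplus\Z a_t\subset D,$$
and a homomorphism $\iota:D_Y\to H(Y)$. Write $\iota(\mathbf a)=(\iota a_1,\ldots,\iota a_t)$ and $\hat{\mathbf a}=(\hat a_1,\ldots,\hat a_t)$. We require the following.
\begin{enumerate}
\item[(S1)] On $E_n$ the map $\iota$ is the pull-back of a lift as in Lemma~\ref{topclasses}(ii).
\item[(S2)] There is a $b^*\sim o$ with $\Phi(b^*)\neq\Phi(o)$.
\item[(S3)] The increments $\delta_{o,b}(\iota(\mathbf a))$, $b\sim o$, generate $\Z^t$.
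\item[(S4)] We have $\hat{\mathbf a}=\sum_jp_j\xi_j$ for some non-negative $p_j\in\Aff(S)$ with sum $1$ and some $\xi_j\in\R^t$. Each $\xi_j$ is interior to the convex hull of the means of $\iota(\mathbf a)$ over the finite orbits in $Y^\infty$.
\end{enumerate}
For a stage we always take $w$ at least as large as the radius of $\Phi$, and so large that $B$ contains representatives of all classes in $\iota(D_Y)$.

\begin{prop}\label{measure}
For every stage and every such $w$ there is an admissible $\pi$ which vanishes on the coboundaries in $B$ and satisfies $\pi\circ\iota=\mathrm{id}$.
\end{prop}
\begin{proof}
Let $\pi$ be any admissible homomorphism. Suppose that $f\in B$ represents $\iota(e)$, $e\in E_n$. By (S1), $f$ is annihilated by $\Lambda$. So $\pi(f)=\epsilon(f)$, and~(\ref{split}) gives $\gamma(e)=\gamma(\epsilon(f))$. As $\gamma$ is injective, $\pi(f)=e$. For $e=0$ this is the claim about coboundaries. It remains to find an admissible $\pi$ with $\pi(\chi_i)=a_i$, where $\chi_i\in B$ represents $\iota(a_i)$.

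Let $P:B^\vee\otimes\R\to\R^t$ be evaluation at $\chi_1,\ldots,\chi_t$. By (S3) we have $P(\Lambda)=\Z^t$, so $P(\Pi^\circ)$ is the interior of $P(\Pi)$. By (S4) and Lemma~\ref{contents}(ii), this interior contains each $\xi_j$. Choose $\zeta_j\in\Pi^\circ$ with $P\zeta_j=\xi_j$. Then $\Theta=\sum p_j\zeta_j$ is a continuous affine map $S\to\Pi^\circ$, and $P\Theta=\hat{\mathbf a}$.

Choose $\lambda_1,\ldots,\lambda_t\in\Lambda$ which $P$ takes to the standard basis, and a basis $(\mu_l)$ of $\Lambda\cap\ker P$. Put
$$\pi_0=\epsilon+\sum_i\lambda_i\,(a_i-\epsilon(\chi_i)).$$
Then $\pi_0(\chi_i)=a_i$. Both $\Theta$ and $\hat\pi_0$ take values in $\omega+\Lambda_\R$, and $P\Theta=P\hat\pi_0$. So $\Theta-\hat\pi_0=\sum q_l\mu_l$ with $q_l\in\Aff(S)$. Since $\hat D$ is dense, we can choose $d_l\in D$ with $\hat d_l$ as close to $q_l$ as we wish. The set $\Theta(S)\subset\Pi^\circ$ is compact, so $\pi=\pi_0+\sum\mu_l\,d_l$ is admissible for a good enough choice.
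\end{proof}

The simplex property of $S$ enters through the next lemma.

\begin{lemma}\label{simplex}
Let $a_1,\ldots,a_t\in D$, and let $\Xi\subset\R^t$ be an open convex set containing $\hat{\mathbf a}(S)$. Then $\hat{\mathbf a}=\sum_{j=1}^mp_j\xi_j$ for some $\xi_j\in\Xi$ and some non-negative $p_j\in\Aff(S)$ with sum $1$.
\end{lemma}
\begin{proof}
Choose a bounded polytope in $\Xi$ defined by inequalities $c_0+\sum c_ix_i\geq0$ with integer coefficients, all of which are strict on $\hat{\mathbf a}(S)$. The elements $c_0+\sum c_i\hat a_i$ of $\hat D$ are positive. As $\hat D$ is a direct limit of groups $\Z^m$, there are a positive homomorphism $\psi:\Z^m\to\hat D$ and lifts $u^*,a_i^*\in\Z^m$ of $1,\hat a_i$ such that $u^*$ and all the vectors $c_0u^*+\sum c_ia_i^*$ are non-negative.

If the coordinate $u^*_j$ is zero, then all $a^*_{ij}$ are zero because the polytope is bounded. Discard such $j$. For the others put $\xi_j=(a^*_{ij}/u^*_j)_i$ and $p_j=u_j^*\psi(e_j)$, where $e_j$ is the $j$-th basis vector.
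\end{proof}

\begin{prop}\label{step}
Suppose we are given a stage, a number $w$ as above, an admissible $\pi$, and an element $a\in D^+\setminus\{0\}$. Then there are a stage $(Y',o',\Phi',D_{Y'},\iota')$ and a map $\phi:Y'\to Y$ with the properties below. Here
$$Y'=W_{R'}(F_{n'})\times Z\times\Col_r\times L^G,$$
where $n'>n$, $L$ is a finite set, and $r$ and $R'\geq R$ may be taken arbitrarily large. We write $\pr:Y'\to Y$ for the natural map.
\begin{enumerate}
\item[(1)] We have $\pi(B)\subset D_{Y'}$, and $[f\circ\phi]=\iota'\pi(f)$ for all $f\in B$.
\item[(2)] We have $a\in D_{Y'}$ and $\iota'(a)\in H(Y')^+$.
\item[(3)] The maps $\phi$ and $\pr$ induce the same map on $\HH^k$ for $k<d$.
\item[(4)] If $f\in B$ is non-negative and $f\circ\phi\neq0$, then $\pi(f)\in D^+\setminus\{0\}$, and $f\circ\phi$ does not vanish identically on any orbit.
\item[(5)] We have $\Phi'=\Phi\circ\phi$, and $\Phi'(y)$ determines $\phi(y)$.
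\end{enumerate}
\end{prop}

\begin{proof}
We first construct $\phi$ on $Y'^\infty=W(F_{n'})\times Z\times\Col_r\times L^G$. All implied constants are independent of $r$.

\smallskip

{\bf Step 1: the group $D_{Y'}$.} Write $\pi=\epsilon+\sum\lambda_l\,d_l$. Since $D/E$ is torsion free, there is a subgroup
$$D_{Y'}=E_{n'}\oplus\Z a'_1\oplus\cdots\oplus\Z a'_{t'},\qquad n'>n,$$
which contains $a$ and all the $d_l$. For $\xi\in\R^{t'}$ let $s_\xi:D_{Y'}\to\R$ be the homomorphism which is $\av$ on $E_{n'}$ and takes $(a'_1,\ldots,a'_{t'})$ to $\xi$. Then $s_\xi\circ\pi\in\omega+\Lambda_\R$. So the conditions
$$s_\xi\circ\pi\in\Pi^\circ,\qquad s_\xi(a)>0$$
define an open convex set $\Xi$, and it contains $\hat{\mathbf a}'(S)$ because $\pi$ is admissible. Choose $\xi_1,\ldots,\xi_m\in\Xi$ by Lemma~\ref{simplex}, and put $\zeta_j=s_{\xi_j}\circ\pi$.

Fix $M$ so that Lemma~\ref{fill} holds for every $\zeta_j$. We also require two more things. A translate of the point $b^*$ from (S2), again denoted $b^*$, is a block of size $M$. Every pattern on a ball of radius $w$ which occurs in some block occurs inside $Q_M$ in a block of size $M$.

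\smallskip

{\bf Step 2: the target contents.} Put $L=\{1,\ldots,m\}\times\{-1,0,1\}^{t'}\times\{0,1\}$. For $y\in Y'^\infty$ the factor $\Col_r$ gives tiles. The \emph{label} $(j,v,\beta)\in L$ of a tile $\tau$ is the value of the last factor at its marker. Define $\chi_i(y)$ to be
$$\lfloor|\tau|\,\xi_{ji}\rfloor+v_i$$
if $0$ is the marker of a tile $\tau$ with label $(j,v,\beta)$, and to be zero if $0$ is not a marker. Put $\iota'(a'_i)=[\chi_i]$, and $\iota'=\gamma$ on $E_{n'}$.

For $x=e+\sum n_ia'_i\in D_{Y'}$ we represent $\iota'(x)$ by $\tilde x=\tilde e+\sum n_i\chi_i$, where $\tilde e$ is a function on $W(F_{n'})$ chosen independently of $r$. By Lemma~\ref{topclasses}(i), on a tile with label $(j,v,\beta)$ we have
\begin{equation}\label{estimate}
\tilde x[\tau]=|\tau|\,s_{\xi_j}(x)+O(r^{d-1}).
\end{equation}
In particular, for large $r$ all tile sums of $\tilde a$ are positive, which proves (2).

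With $\tilde\epsilon$ and $\mathbf c$ as in~(\ref{split}), put
$$\mathbf z=\tilde\epsilon+\sum_l\lambda_l\,\tilde d_l+\mathbf c .$$
This $B^\vee$-valued function represents $\iota'\circ\pi$. By~(\ref{split}) and~(\ref{estimate}),
\begin{equation}\label{target}
\mathbf z[\tau]-(\ff\circ\pr)[\tau]\in\Lambda,\qquad \mathbf z[\tau]=|\tau|\,\zeta_j+O(r^{d-1}).
\end{equation}
To get (1), it suffices to arrange that $(\ff\circ\phi)[\tau]=\mathbf z[\tau]$ for every tile.

\smallskip

{\bf Step 3: the map $\phi$.} We obtain $\phi(y)$ by altering $\pr(y)$ in each tile, at sites more than $2w$ away from its complement. Alterations in different tiles do not interact. Every choice below will depend only on $y$ near the tile, after the marker has been translated to $0$. So $\phi$ will be given by a local rule.

Let $\tau$ be a tile with marker $0$. A \emph{cell} is a cube $g+Q_M$ with $g\in MG$. Let $\tau^\circ$ be the union of the cells at distance more than $\rho+2w$ from the complement of $\tau$, and let $K$ be their number. Then $KM^d=|\tau|-O(r^{d-1})$. By Lemma~\ref{glue} there is a $y_1\in Y$ which agrees with $o$ on $\tau^\circ$, and with $\pr(y)$ at distance more than $\rho$ from $\tau^\circ$. Put
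$$z=\mathbf z[\tau](y)-\ff[\tau](y_1)+KM^d\omega .$$
We have $\ff[\tau](y_1)=KM^d\omega+O(r^{d-1})$. Lemma~\ref{contents}(i) and~(\ref{target}) give
$$z\in KM^d\omega+\Lambda,\qquad z=KM^d\zeta_j+O(r^{d-1}).$$
If we fill the $K$ cells with blocks of total content $z$, then the sum of $\ff$ over $\tau$ becomes $\mathbf z[\tau](y)$, as required. By Lemma~\ref{fill} this is possible for large $r$, using every block of size $M$. It remains possible if the blocks in $o(r^d)$ of the cells are prescribed in advance.

We use this freedom to store information. The \emph{message} of $\tau$ consists of $\beta$, $z$ and the pattern of $y_1$ on $\tau\setminus\tau^\circ$. It has $O(r^{d-1})$ bits. Put $\ell=\lfloor r^{1-1/(2d)}\rfloor$, so that $r^{d-1}=o(\ell^d)$ and $\ell=o(r)$. Fill the cells as follows.
\begin{itemize}
\item Divide the cube $Q_{3\ell M}$ into triples of cells that are consecutive in the first coordinate direction. Write the message there, padded with zeros, using the triple of blocks $(b^*,o,o)$ for $0$ and $(b^*,b^*,o)$ for $1$.
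\item Put $o$ in all other cells of the cube $[-12\ell M,12\ell M)^d$.
\item Use Lemma~\ref{fill} to choose the blocks for the remaining cells, by a fixed rule depending only on their number and their required total content. List these cells lexicographically, with the first coordinate varying fastest, and place the blocks in a fixed order, so that equal blocks are consecutive.
\end{itemize}
This defines $\phi$ and proves (1).

\smallskip

{\bf Step 4: decoding.} Put $x=\Phi(\phi(y))$, and call a site $g$ a \emph{defect} if $x(g)\neq x(g+Me_1)$. Each triple of cells in a message contains a defect. So the message cube of a tile contains at least $\ell^d$ defects.

Every defect not caused by a message lies within bounded distance of the boundary of a tile, of the boundary of one of the cubes of side $24\ell M$, or of a place where the ordered list of blocks changes. There are boundedly many such places per tile. A translate of $Q_{3\ell M}$ meets boundedly many tiles, and these are convex. So it contains only $O(\ell^{d-1})$ defects of this kind.

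Hence, for large $r$, a translate of $Q_{3\ell M}$ with at least $\ell^d$ defects contains a defect caused by some message. Enlarge it by $4\ell M$ in every direction. The larger cube contains all defects caused by that message, and no others. Since every triple begins with $b^*$, the lexicographically first of them is at a fixed offset from the marker.

So $x$ determines the markers, and hence the tiles and their messages. The message and the shape of a tile determine $\phi(y)$ on that tile. This proves (5), and shows that $x$ also determines the bit $\beta$ of every tile.

\smallskip

{\bf Step 5: the remaining properties.} Define a map $\{0,1\}^G\times Y'^\infty\to Y$ by carrying out the alteration only in those tiles whose marker has the value $1$ in the first factor. It restricts to $\pr$ over $\mathbf 0$ and to $\phi$ over $\mathbf 1$. So (3) follows from Lemma~\ref{full}.

A pattern of $\phi(y)$ on a ball of radius $w$ arises from $\pr(y)\in Y^\infty$ by finitely many alterations. By Lemma~\ref{contents}(i) it occurs in a block. By the choice of $M$ it then occurs in every tile of every $\phi(y')$. So if $f$ is as in (4), then $f\circ\phi$ is non-zero somewhere on each orbit. Also, evaluation at $f$ is non-negative on $\Pi$ and not identically zero. It is therefore positive on $\Pi^\circ$, and $\pi(f)\in D^+\setminus\{0\}$. This proves (4).

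The maps just constructed, and the facts used to prove (1)--(5), involve only patterns on balls of some finite radius. For (5) this follows by compactness. So for large $R'$ the same local rules define $\phi$ and $\iota'$ on $Y'$, and (1)--(5) continue to hold. By Lemma~\ref{topclasses}(ii) we may also assume (S1).

Let $o'\in Y'^\infty$ be a periodic point whose last component is the constant $(1,0,0)$. Changing $\beta$ at one marker gives (S2), by Step~4. Changing one $v_i$ from $0$ to $1$ at one marker gives (S3).

Finally, replace the last component of $o'$ by a constant $(j,v,0)$. The mean of $\chi_i$ over the resulting orbit is $\xi_{ji}+\kappa(v_i-c_{ji})$. Here $\kappa>0$ is the density of the markers, and $c_{ji}\in[0,1)$ does not depend on $v$. As $v$ runs over $\{\pm1\}^{t'}$ we get the vertices of a box with $\xi_j$ in its interior. This is (S4).
\end{proof}

\subsection{Passing to the limit}

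{\bf Proof of Theorem~\ref{main1}.} Start with the stage $Y_0=W_R(F)\times\{0,1\}^G$, where $R$ is large, $o$ is a constant point, $\Phi_0$ is the second projection and $D_{Y_0}=E_0$. Apply Propositions~\ref{measure} and~\ref{step} alternately. We get stages $Y_i$, groups $B_i\subset C(Y_i)$, homomorphisms $\pi_i:B_i\to D$, and maps $\phi_i:Y_{i+1}\to Y_i$. We make the choices so that
\begin{itemize}
\item the parameters $R$ and $r$ tend to infinity;
\item the element $a$ in Proposition~\ref{step} runs through all of $D^+\setminus\{0\}$;
\item $B_i\circ\phi_i\subset B_{i+1}$, and every function on every $Y_i$ pulls back to an element of $B_{i'}$ for large $i'$.
\end{itemize}
The last condition can be met because the groups $C(Y_i)$ are countable and $w$ may be taken arbitrarily large. Let $X$ be the inverse limit of the $Y_i$ along the maps $\phi_i$.

The system $X$ maps to $\Col_r$ for arbitrarily large $r$, so the action is free. By (4), every non-empty clopen subset of $X$ meets every orbit, so the action is minimal. The maps $\Phi_i$ agree on $X$, and by (5) their common value determines every coordinate of a point of $X$. So $X$ embeds in $\{0,1\}^G$.

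Let $k<d$. By (3), the group $\HH^k(X)$ is the direct limit of the $\HH^k(Y_i)$ along the maps $\pr^*$. Since $R\to\infty$, the systems $Y_i$ and $Y_i^\infty$ have the same inverse limit along the maps $\pr$. By Lemmas~\ref{mv} and~\ref{tower}(i) we get
$$\HH^k(X)\cong\varinjlim_i\HH^k(Y_i^\infty)\cong\varinjlim_nH^k((F_n)_{hG})\cong H^k(T\times F).$$

For $f\in B_i$, property (1) and Proposition~\ref{measure} give
$$\pi_{i+1}(f\circ\phi_i)=\pi_{i+1}\iota_{i+1}\pi_i(f)=\pi_i(f).$$
So the $\pi_i$ define a homomorphism $\pi:H(X)\to D$, and $\pi[1]=u$. If $\pi_i(f)=0$, then $[f\circ\phi_i]=0$ by (1), so $\pi$ is injective.

A non-negative function on $X$ comes from a non-negative element of some $B_i$, so $\pi(H(X)^+)\subset D^+$ by (4). By (2), every element of $D^+$ is the image of an element of $H(X)^+$. As $D^+$ generates $D$, the map $\pi$ is an isomorphism of ordered groups.~$\square$

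\medskip

{\bf Proof of Theorem~\ref{main}.} We have proved (a)$\Rightarrow$(c). A free minimal system has no isolated points, so (c)$\Rightarrow$(b).

The implication (b)$\Rightarrow$(a) is essentially known, and we recall the argument. Let $X$ be a free minimal Cantor system, let $S$ be the simplex of its invariant probability measures, and represent $H(X)$ in $\Aff(S)$ by integration. By~\cite{gmps} some minimal homeomorphism of $X$ has the same orbits, and hence the same invariant measures. So the image of $H(X)$ is dense by~\cite{hps,ehs}.

By minimality, a non-zero non-negative function has positive integral for every measure in $S$. Conversely, suppose that $f\in C(X)$ has this property. For each $r$, freeness gives a finite clopen partition of $X$ whose members are disjoint from their translates by all $g$ with $0<|g|\leq r$. Colouring its members greedily we get a map $X\to\Col_r$. For large $r$ all tile sums of $f$ are positive, since otherwise a limit of averages over tiles would be an invariant measure for which the integral of $f$ is not positive. So $[f]\in H(X)^+$, and $H(X)$ is a Choquet group.~$\square$

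\end{document}
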